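# A dual projected gradient method for streaming Max-Cut and other constraint satisfaction problems in sublinear space

Claude

*Autonomous unpublished manuscript*

**Abstract.** In one pass over the edges of an $n$-vertex graph, approximating the maximum cut value within any constant ratio above $1/2$ takes $\Omega(n)$ bits. We show that this barrier disappears with polylogarithmically many passes. For every fixed $\epsilon>0$ and every $k\le n$, the Goemans–Williamson ratio $0.878\ldots-\epsilon$ is attained on all graphs with $(k\log n)^{O(1)}$ passes and $O(n/k)+(k\log n)^{O(1)}$ bits. The same holds for every constraint satisfaction problem, with the ratio of its basic semidefinite relaxation. The algorithm is a dual gradient method that projects only onto a box, as in the method of Nakagaki, Fukuda, Kim and Yamashita. Its iterates are never stored. The linear matrix inequality is handled by a short power iteration, which either finds a locally computable separating matrix or shows that few violating directions remain.

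## 1 Introduction

Let $\mathcal F$ be a fixed family of predicates $[q]^r\to\{0,1\}$, none identically zero. An instance has $n$ variables and $m\le n^{O(1)}$ constraints. Constraint $e$ applies a predicate $P_e\in\mathcal F$ to $r$ distinct variables, and $\mathrm{opt}$ is the largest fraction of constraints that one assignment satisfies. The basic semidefinite relaxation is
$$
(\mathcal S)\qquad \mathrm{sdp}:=\max\ \frac1m\sum_e \mathbb E_{a\sim\pi_e}P_e(a)\quad\text{s.t.}\quad \mathrm{Gram}_e(u)=\mathbb E_{a\sim \pi_e}E_a\ \text{ for all } e .
$$
Its variables are distributions $\pi_e$ on $[q]^r$, a vector $u_0$, and vectors $u_{v,c}$ for $v\in[n]$, $c\in[q]$. Here $\mathrm{Gram}_e(u)$ is the Gram matrix of $u_0$ and the vectors of the variables $v_1,\dots,v_r$ of $e$, so it has order $h:=1+rq$. We set $E_a:=\chi_a\chi_a^\top$, where $\chi_a\in\{0,1\}^h$ has ones at the indices $0,(v_1,a_1),\dots,(v_r,a_r)$.

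Let $\alpha(\mathcal F)$ be the infimum of $\mathrm{opt}/\mathrm{sdp}$ over all instances. For Max-Cut it is at least $\alpha_{GW}=0.878\ldots$ [11]. Under the Unique Games Conjecture, no polynomial-time algorithm has a better constant ratio than $\alpha(\mathcal F)$ unless P = NP [24]. For Max-Cut, a recent preprint [19] removes the conjecture.

We study the estimation of $\mathrm{opt}$ in the streaming model. The constraints are read in an adversarial order, which is the same in each pass. All memory is counted, including stored random bits.

Sampling $O(n/\epsilon^2)$ constraints gives the ratio $1-\epsilon$ with $O(n\log n)$ bits, so the question is what can be done with $o(n)$ bits. For Max-Cut in one pass, Kapralov, Khanna and Sudan [15] proved a polynomial lower bound for beating the trivial ratio $1/2$, and Kapralov and Krachun [16] raised it to $\Omega(n)$. Assadi et al. [4] gave multi-pass lower bounds for ratios close to one. Fei, Minzer and Wang [8] proved that beating $1/2$ in $p$ passes takes $\Omega(n^{1/3}/p)$ bits. They extended this to every $\mathcal F$, with the ratio of the basic linear relaxation in place of $1/2$ [9].

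Better ratios in sublinear space are known for graphs of polynomially large average degree [6] and for expanders [22]. Bipartiteness testers [12, 10] need no expansion, but they do not separate $\mathrm{opt}\ge1-\epsilon$ from $\mathrm{opt}\le1/2+\epsilon$ for constant $\epsilon$. Fast and memory-efficient semidefinite solvers [3, 27, 17, 26] store vectors of length $n$. To our knowledge, it has been open whether any constant ratio above $1/2$ is possible on all graphs with $o(n)$ bits and $n^{o(1)}$ passes.

We answer this question affirmatively. Theorem 4.5 attains the ratio $\alpha(\mathcal F)-\epsilon$ for every $\mathcal F$, with either of the following resources:

- polylogarithmically many passes and $O(n/\log^{c}n)$ bits, for any fixed $c$;
- $O(n^{\gamma})$ passes and $O(n^{1-\gamma'})$ bits, for any fixed $\gamma>0$ and some $\gamma'>0$.

We reduce the task to an $\ell_1$-penalized problem over $\mathcal X:=\{X\in\mathbb S^N:X\succeq O,\ X_{ii}\le1\}$:
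$$
(\mathcal P)\qquad f^*:=\max_{X\in\mathcal X,\ \pi}\ \frac1N\Big[C\bullet X+\sum_e\big(\mathbb E_{\pi_e}p_e(a)-\rho\,\|X[S_e]-\mathbb E_{\pi_e}E_a\|_1\big)\Big].
$$
Its data satisfy three assumptions:

1. The *blocks* $S_e\subset[N]$ are disjoint and have size $h$.
2. A graph $H$ on $[N]$, with degrees at most a constant $\Delta\ge2$, contains each block as a clique and contains the off-diagonal support of the symmetric matrix $C$.
3. We have $0\le p_e\le1$, $\rho\ge0$, and $\sum_j|C_{ij}|+h\rho\le1/2$ for all $i$.

The dual variables are $z=(y,W)$, where $y\in\mathbb R^N$ and $W$ is symmetric and zero outside the diagonal blocks $S_e\times S_e$:
$$
(\mathcal D)\qquad
\begin{array}{ll}
\min & g(z):=\frac1N\big[\sum_iy_i+\sum_e\max_a\,(p_e(a)-W[S_e]\bullet E_a)\big]\\[2pt]
\text{s.t.} & 0\le y_i\le\frac12,\quad |W_{ij}|\le\rho,\quad M(z):=C+W-\mathrm{Diag}(y)\preceq O .
\end{array}
$$

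Our outer loop takes its box-only projection from the method of Nakagaki, Fukuda, Kim and Yamashita [18] for log-determinant problems. There too, an $\ell_1$ term leads to a dual feasible set that is a box intersected with a linear matrix inequality (LMI). They project only onto the box, treat the LMI separately, and obtain the search direction from a bounded primal matrix computed from the dual slack. We use this splitting to save memory. The box projection acts on each coordinate separately. Hence, if each entry of the primal matrix depends only on a small neighborhood in $H$, so does each entry of the next iterate, and it can be recomputed when needed.

The Cholesky factor and the inverse used in [18] are not local, and our main work is to handle the LMI locally. We run a power iteration that permanently penalizes a coordinate once its accumulated weight exceeds one. After $O(\log b)$ steps it either yields a bounded separating matrix, or leaves a penalized matrix with only $O(N/b)$ large eigenvalues. In the second case the test can be finished in a sketch of dimension $\lceil N/b\rceil$. This dichotomy is in the spirit of Arora, Barak and Steurer [2]. The point here is that it is reached within radius $O(\log b)$, where neighborhoods have size $b^{O(1)}$.

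Section 2 states the method and Section 3 proves its convergence. Section 4 implements it on a stream and proves the main theorem. Section 5 concludes.

### 1.1 Notation

We write $A\bullet B=\mathrm{Tr}(A^\top B)$. The norms $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ are the Euclidean (Frobenius), spectral and entrywise $\ell_1$ norms. Pairs $(y,W)$ carry the product inner product. The sum of $|X_{ij}|$ over all $(i,j)$ with $i=j$ or $ij\in H$ is denoted by $\|X\|_H$.

The principal submatrix of $X$ on $S$ is $X[S]$. For $U\subset[N]$, $I_U$ is the diagonal projection onto the coordinates in $U$. For a nonzero vector or matrix $Z$, we put $\mathcal R_A(Z):=Z\bullet AZ/\|Z\|^2$.

The box in $(\mathcal D)$ is $\mathcal B$, and $P_{\mathcal B}$ is the projection onto it. For $z\in\mathcal B$, the absolute row sums of $M(z)$ are at most $1$, so $\|M(z)\|_2\le1$. Constants in $O(\cdot)$ may depend on $q$, $r$, $\Delta$ and the accuracy.

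## 2 Projected Gradient Method for the Dual Problem

Fix an accuracy $\beta\le1/8$ with $1/\beta$ an integer, and an integer compression factor $2\le b\le N$. Put
$$
K:=8/\beta,\qquad \eta:=\beta^3/256,\qquad \theta:=\eta\beta,\qquad \delta:=\theta/4 .
$$
Let $j$ be the least integer with $\big(\frac{1+\theta}{1+6\theta}\big)^j\le\delta$, and put
$$
\omega:=\frac{\beta^2}{4^jK},\quad \mu:=\frac{\beta\omega}{16},\quad \nu:=(\eta\mu)^2,\quad R:=\Big\lfloor\frac{2h}{\mu^2}\Big\rfloor+1,\quad \zeta:=\frac{\beta}{60R}.
$$
None of these depends on $N$ or $b$. Let $T$, $T'$ and $u$ be the least positive integers with
$$
(1+\theta)^{2T}\ge\frac{2b}{\nu\zeta\delta^2},\qquad (1+\theta)^{2T'}\ge\frac N\nu,\qquad \frac{4(\Delta+1)}\beta\sqrt{\frac2u}\le\frac\zeta{T'} .\tag{1}
$$
Then $T=O(\log b)$, $T'=O(\log N)$ and $u=O(\log^2N)$.

For the current matrix $M=M(z)$ and a set $U\subset[N]$, define
$$
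A(U):=I+\eta\,(M-\beta I-KI_U).
$$
The matrix in parentheses has absolute row sums at most $10/\beta$. Hence $O\preceq A(U)\preceq2I$, and the absolute row sums of $A(U)$ are at most $2$. Enlarging $U$ decreases $A(U)$ in the semidefinite order.

The following procedure examines the LMI.

**Algorithm 2.1** (Probe). The input is a matrix $O\preceq\Gamma\preceq I$, a set $U_0$ and a length $\bar t$.

- **Step 0.** Set $G_0:=\sqrt\nu\,I$.
- **Step 1.** For $t=1,\dots,\bar t$, let $F_t:=\Gamma G_{t-1}$ and form a surrogate $\widehat F_t$ with $N$ rows, as specified in Algorithm 2.2. Set
$$
U_t:=U_0\cup\Big\{i:\sum_{t'\le t}(\widehat F_{t'}\widehat F_{t'}^\top)_{ii}>1\Big\},\qquad Q_t:=I-I_{U_t},\qquad G_t:=\Gamma A(U_t)F_t .
$$
- **Step 2.** If $\sum_t\|\widehat F_t\|^2\ge\omega N$, return the matrix $X:=\sum_tQ_t\widehat F_t\widehat F_t^\top Q_t$. Otherwise return the set $U_{\bar t}$.

We call the probe first with $\Gamma=I$ and then with a matrix $\Gamma$ of rank at most $s:=\lceil N/b\rceil$. The latter is built from a CountSketch [7], used as in a randomized range finder [13].

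Cut $[N]$ into at most $b$ intervals of length at most $s$. Map each interval injectively into $\mathbb Z_s$ by an independent uniform cyclic shift, and call the resulting map $\iota$. Let $\Omega\in\mathbb R^{N\times s}$ have entries $\Omega_{i,\iota(i)}=\xi_i$ and zeros elsewhere, where the $\xi_i$ are 4-wise independent uniform signs, independent of $\iota$. Two indices collide under $\iota$ with probability at most $1/s$, and $\|\Omega\|_2^2\le b$. Given $U$, set
$$
\Phi:=A(U)^T\Omega,\qquad L:=4^Tb,\qquad J:=\lceil Lb/\delta^2\rceil,\qquad \Gamma:=I-(I-\Phi\Phi^\top/L)^J.\tag{2}
$$
The superscript $T$ is a power; transposes are written $\top$. Since $\|\Phi\|_2^2\le L$, we have $O\preceq\Gamma\preceq I$.

**Algorithm 2.2** (Dual projected gradient method).

- **Step 0.** Set $\tau:=-1$ and $z:=0$.
- **Step 1.** If $g(z)>\tau+\beta$, let $a_e$ be the first maximizer in the definition of $g(z)$ for each block. Set $D:=(-\mathbf 1,\bigoplus_eE_{a_e})$ and go to Step 5.
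- **Step 2.** Run the probe on $(I,\emptyset,T)$ with $\widehat F_t=F_t$. If it returns a matrix $X$, go to Step 4. Otherwise let $U$ be the returned set.
- **Step 3.** Draw a fresh $\Omega$, define $\Gamma$ by (2), and run the probe on $(\Gamma,U,T')$ with $\widehat F_t=F_t\Xi_t/\sqrt u$. Here $\Xi_t$ is a fresh $N\times u$ matrix with independent columns, each consisting of 4-wise independent uniform signs. Rounding errors that change $\widehat F_t\widehat F_t^\top$ by at most $\nu/T'$ in $\|\cdot\|_H$ are allowed. If the probe returns a set, stop and output $\tau$. Otherwise let $X$ be the returned matrix.
- **Step 4.** Set $D:=(\mathrm{diag}\,X,\,-\bigoplus_eX[S_e])$.
- **Step 5.** Set $z:=P_{\mathcal B}\big(z+\frac\mu{2h}D\big)$. If $R$ updates have now been made with the current $\tau$, set $\tau:=\tau+\beta$ and $z:=0$. If $\tau>1$, stop and output $1$. Otherwise return to Step 1.

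The alternation between objective steps and constraint steps is Polyak's switching rule [23].

## 3 Convergence Analysis

Theorem 3.8 states that the output is within $9\beta$ of $f^*$ with high constant probability. Lemma 3.2 gives the duality relations. Lemma 3.3 bounds products of ordered matrices and is used in Lemma 3.4, which describes the two outcomes of a probe. Lemma 3.5 controls the surrogates. Lemma 3.6 justifies the stopping rule, and Lemma 3.7 bounds the number of updates.

We first collect three standard facts.

**Proposition 3.1.**

- **(P1)** $\|P_{\mathcal B}(z)-z'\|\le\|z-z'\|$ for $z'\in\mathcal B$.
- **(P2)** If $A\succeq O$ and $\mathcal R_A(Z)>0$, then $\|AZ\|\ge\mathcal R_A(Z)\|Z\|$ and $\mathcal R_A(AZ)\ge\mathcal R_A(Z)$.
- **(P3)** For 4-wise independent uniform signs $\xi_i$, vectors $x,x'$, and $c_{il}=c_{li}\in\{0,1\}$,
$$
\mathbb E\Big(\sum_{i\ne l}c_{il}\xi_i\xi_lx_ix'_l\Big)^2\le2\sum_{i\ne l}c_{il}\,x_i^2x_l'^2 .
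$$

Property (P1) holds for any closed convex set. For (P2), the moments $m_i=Z\bullet A^iZ$ satisfy $m_1/m_0\le m_2/m_1\le m_3/m_2$ by the Cauchy–Schwarz inequality. In (P3), the left side equals $\sum_{i<l}c_{il}(x_ix'_l+x_lx'_i)^2$.

**Lemma 3.2.** Problem $(\mathcal D)$ has a feasible point $z^*$ with $g(z^*)=f^*$, and $f^*\in[-1,1]$. For every $z\in\mathcal B$ there is $X\in\mathcal X$ with
$$
f^*\le g(z)+M(z)\bullet X/N .
$$

*Proof.* For symmetric $B$ we have $-\rho\|B\|_1=\min_{|W_{il}|\le\rho}W\bullet B$. The minimax theorem therefore gives
$$
Nf^*=\min_W\Big[\psi(W)+\sum_e\max_a\,(p_e(a)-W[S_e]\bullet E_a)\Big],\qquad \psi(W):=\max_{X\in\mathcal X}(C+W)\bullet X .\tag{3}
$$
By semidefinite duality, $\psi(W)=\min\{\sum_i y_i:y\ge0,\ \mathrm{Diag}(y)\succeq C+W\}$. Both problems are strictly feasible, so both optima are attained. Complementary slackness gives $y_i=y_iX_{ii}=((C+W)X)_{ii}\le1/2$. Applying this to a minimizer $W$ in (3) yields $z^*$.

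For any $z=(y,W)\in\mathcal B$, let $X$ attain $\psi(W)$. Then $\psi(W)\le M(z)\bullet X+\sum_iy_i$, and (3) gives the stated inequality.

Finally, there are at most $N/h$ blocks. Thus $f^*\le1/2+1/h\le1$, and $X=O$ gives $f^*\ge-h\rho\ge-1$. ∎

The matrices $A(U_t)$ do not commute, so their product could in principle be much smaller than their powers. Monotonicity rules this out. The proof is a discrete form of the logarithmic convexity argument for evolution equations [1].

**Lemma 3.3.** If $B_1\succeq B_2\succeq\dots\succeq B_t\succeq O$, then $\|B_t\cdots B_1\|^2\ge\mathrm{Tr}\,B_t^{2t}$.

*Proof.* Let $x_t$ be a unit eigenvector of $B_t$ with eigenvalue $\lambda>0$, and put $x_{i-1}:=B_ix_i$. If $i\ge2$ and $\mathcal R_{B_i}(x_i)\ge\lambda$, then (P2) gives
$$
\mathcal R_{B_{i-1}}(x_{i-1})\ge\mathcal R_{B_i}(x_{i-1})\ge\mathcal R_{B_i}(x_i)\ge\lambda .
$$
Hence $\mathcal R_{B_i}(x_i)\ge\lambda$ for all $i$, and (P2) gives $\|x_{i-1}\|\ge\lambda\|x_i\|$. It follows that $\|B_1\cdots B_tx_t\|^2\ge\lambda^{2t}$. Sum over an orthonormal eigenbasis of $B_t$ and transpose the product. ∎

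We call a run of the probe *accurate* if
$$
\sum_t\|\widehat F_t\widehat F_t^\top-F_tF_t^\top\|_H\le\frac\beta4\sum_t\|F_t\|^2+\nu N .\tag{4}
$$

**Lemma 3.4.** Consider an accurate run of Algorithm 2.1.

1. If it returns a matrix $X$, then $X\in\mathcal X$ and $M\bullet X\ge\mu N$.
2. If it returns a set $U$, then $|U\setminus U_0|\le\omega N$ and $\mathrm{Tr}\,(\Gamma A(U)\Gamma)^{2\bar t}\le N/\nu$.

*Proof.* Let $B:=M-\beta I-KI_{U_t}$. Split a vector $x$ as $x'+x''$ with $x'=Q_tx$. We have $2x'^\top Mx''\le\frac\beta4\|x'\|^2+\frac4\beta\|x''\|^2$ and $K\ge1+4/\beta$. Hence
$$
x^\top Bx\le x'^\top Mx'-\tfrac{3\beta}4\|x\|^2 .
$$
Moreover $\eta\|B\|_2^2\le100\eta/\beta^2\le\beta/2$. Expanding $\|x+\eta Bx\|^2$ gives
$$
\|A(U_t)x\|^2\le\|x\|^2+2\eta\big(x'^\top Mx'-\tfrac\beta2\|x\|^2\big).
$$
Apply this to the columns of $F_t$. Since $\|\Gamma\|_2\le1$, we obtain
$$
\|G_t\|^2\le\|G_{t-1}\|^2+2\eta\big(M\bullet Q_tF_tF_t^\top Q_t-\tfrac\beta2\|F_t\|^2\big).
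$$
Put $w:=\sum_t\|F_t\|^2/N$ and $\widehat w:=\sum_t\|\widehat F_t\|^2/N$. Summing over $t$ and using $\|G_0\|^2=\nu N$ gives
$$
\sum_tM\bullet Q_tF_tF_t^\top Q_t\ge\Big(\frac{\beta w}2-\frac\nu{2\eta}\Big)N .\tag{5}
$$
By (4), $|\widehat w-w|\le\beta w/4+\nu$. Also $\nu\le\omega/4$.

In case 1 we have $\widehat w\ge\omega$, so $w\ge\omega/2$. For each $i$, the times with $i\notin U_t$ form an initial segment, on which the accumulated weight is at most one. Thus $X_{ii}\le1$ and $X\in\mathcal X$. The entries of $M$ have modulus at most one and vanish outside $H$ and the diagonal. Therefore (4) and (5) give
$$
\frac{M\bullet X}N\ge\frac{\beta w}4-\frac\nu\eta\ge2\mu-\mu=\mu .
$$

In case 2 we have $\widehat w<\omega$. Each element of $U\setminus U_0$ contributes more than one to $N\widehat w$, which proves the first claim. Further, $w\le2\omega$, so
$$
\|G_{\bar t}\|^2\le4\|F_{\bar t}\|^2\le8\omega N\le N .
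$$
The matrices $B_t:=\Gamma A(U_t)\Gamma$ are positive semidefinite and decreasing, and $G_{\bar t}=\sqrt\nu\,B_{\bar t}\cdots B_1$. Lemma 3.3 completes the proof. ∎

**Lemma 3.5.** The probe in Step 2 is always accurate. Given everything that precedes it, the probe in Step 3 is accurate with probability at least $1-\zeta$.

*Proof.* The first claim is immediate. In Step 3, the matrix $Y:=F_tF_t^\top$ is determined before $\Xi_t$ is drawn. By (P3), the $(i,l)$ entry of $F_t\Xi_t\Xi_t^\top F_t^\top/u-Y$ has expected modulus at most
$$
\sqrt{2Y_{ii}Y_{ll}/u}\le\sqrt{2/u}\,(Y_{ii}+Y_{ll})/2 .
$$
So the expected error in $\|\cdot\|_H$ is at most $(\Delta+1)\sqrt{2/u}\,\|F_t\|^2$. By Markov's inequality and (1), the error exceeds $\frac\beta4\|F_t\|^2$ with probability at most $\zeta/T'$. Take a union bound over $t$. Rounding adds at most $\nu$ in total. ∎

Step 3 examines only a subspace of dimension at most $s$. The next lemma shows that this is enough.

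**Lemma 3.6.** Suppose that an iteration reaches Step 3 with $f^*>g(z)+8\beta$. With probability at least $1-\zeta$ over $\Omega$, every accurate run of the probe in Step 3 returns a matrix.

*Proof.* Let $A:=A(U)$. Lemma 3.4, applied to Step 2, gives $|U|\le\omega N$ and $\|A^T\|^2\le N/\nu$. By Lemma 3.2 there is $X=VV^\top\in\mathcal X$ with $M\bullet X\ge8\beta N$. We fix $V$ before $\Omega$ is drawn. Its rows have norm at most one, and $8\beta N\le\|V\|^2\le N$. Since $K\omega\le\beta$,
$$
V\bullet AV-\|V\|^2\ge\eta(8\beta-\beta-K\omega)N\ge6\theta\|V\|^2 .
$$
Put $Z:=A^jV$. By (P2),
$$
\mathcal R_A(Z)\ge1+6\theta,\qquad \|Z\|\ge(1+6\theta)^j\|V\| .
$$
The rows of $Z$ have norm at most $2^j$. Thus every $U'\supset U$ with $|U'\setminus U|\le\omega N$ satisfies
$$
\mathcal R_{A(U')}(Z)\ge1+6\theta-\frac{\eta K\omega N4^j}{8\beta N}\ge1+5\theta .\tag{6}
$$

We next show that $\Gamma$ nearly fixes $Z$. Write $Z=Z_0+Z_1$, where $Z_0$ and $Z_1$ are the projections onto the eigenspaces of $A$ with eigenvalues below $1+\theta$ and at least $1+\theta$, respectively. By the choice of $j$,
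$$
\|Z_0\|\le(1+\theta)^j\|V\|\le\delta\|Z\| .
$$
Also $Z_1=A^TY$ for a matrix $Y$ with $\|Y\|\le(1+\theta)^{-T}\|Z\|$.

Apply (P3) to each row of $A^T$ and each column of $Y$, with $c_{il}$ indicating $\iota(i)=\iota(l)$. Averaging over $\iota$ and using (1),
$$
\mathbb E\|\Phi\Omega^\top Y-Z_1\|^2=\mathbb E\|A^T(\Omega\Omega^\top-I)Y\|^2\le\frac2s\|A^T\|^2\|Y\|^2\le\zeta\delta^2\|Z\|^2 .
$$
So $\|\Phi\Omega^\top Y-Z_1\|\le\delta\|Z\|$ with probability at least $1-\zeta$. Assume that this event holds.

For $0\le x^2\le L$ we have $|x|(1-x^2/L)^J\le\sqrt{L/J}$. Hence
$$
\|(I-\Gamma)\Phi\Omega^\top Y\|\le\sqrt{Lb/J}\,\|Y\|\le\delta\|Z\| .
$$
The three estimates together give $\|(I-\Gamma)Z\|\le3\delta\|Z\|$.

Suppose now that an accurate run returns a set $U'$. Lemma 3.4 makes (6) applicable. As $O\preceq A(U')\preceq2I$,
$$
\mathcal R_{\Gamma A(U')\Gamma}(Z)\ge1+5\theta-12\delta=1+2\theta .
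$$
Therefore $\mathrm{Tr}\,(\Gamma A(U')\Gamma)^{2T'}\ge(1+2\theta)^{2T'}>N/\nu$, contradicting Lemma 3.4. ∎

**Lemma 3.7.** If all probes are accurate and $\tau\ge f^*$, the algorithm stops before making $R$ updates with this $\tau$.

*Proof.* Take $z^*$ from Lemma 3.2. In Step 1, $-D$ is a subgradient of $Ng$ at $z$, so
$$
D\bullet(z^*-z)\ge N(g(z)-f^*)>\beta N\ge\mu N .
$$
In Step 4, Lemma 3.4 and $M(z^*)\preceq O$ give
$$
D\bullet(z^*-z)=(M(z)-M(z^*))\bullet X\ge\mu N .
$$
In both cases the entries of $D$ have modulus at most one, so $\|D\|^2\le2hN$. By (P1), an update reduces $\|z-z^*\|^2$ by at least $\mu^2N/(2h)$. The initial value is $\|z^*\|^2\le N$, so there are at most $2h/\mu^2<R$ updates. ∎

**Theorem 3.8.** Algorithm 2.2 performs at most $3R/\beta$ iterations. With probability at least $9/10$, its output is within $9\beta$ of $f^*$.

*Proof.* At most $3/\beta$ values of $\tau$ are tried. The exceptional events of Lemmas 3.5 and 3.6 have total probability at most $2\zeta\cdot3R/\beta=1/10$. Assume that none occurs. By Lemma 3.7, the algorithm stops in Step 3 with $\tau\le f^*+\beta$. At that moment $g(z)\le\tau+\beta$, so Lemma 3.6 gives $f^*\le\tau+9\beta$. ∎

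## 4 Streaming Implementation

### 4.1 Evaluating the iterates locally

The *record* of a node $i\in[N]$ consists of its neighbors in $H$, its row of $C$, and its block together with $p_e$, if it lies in a block. We assume that the numerical data of $(\mathcal P)$ come from a fixed finite set of rationals.

**Lemma 4.1.** Let $N\le n^{O(1)}$. Suppose that the records of any $B$ nodes can be fetched with $O(1)$ passes and $O(B\log n)$ bits. Then Algorithm 2.2 can be run with $(b\log n)^{O(1)}$ passes and
$$
O\big((N/b)\log^4n\big)+(b\log n)^{O(1)}
$$
bits, in polynomial time.

*Proof.* *Stored data.* For each iteration we store the branch taken and the random seeds. The columns of $\widehat F_t$ in Step 3 lie in the range of $\Phi$. We represent each as $\Phi x$ and store only $x\in\mathbb R^s$. There are $O(T'u)=O(\log^3n)$ such vectors, and we show below that $O(\log n)$ bits per entry suffice.

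*Locality.* Call a vector, set or matrix *$\ell$-local* if its $i$th entry or row is determined by the stored data and the records within distance $\ell$ of $i$. Suppose that $z$ is $\ell$-local.

In Step 2, row $i$ of $F_{t+1}=A(U_t)F_t$ depends on row $i$ of $M$, on row $i$ of $F_1,\dots,F_t$, and on the neighboring rows of $F_t$. By induction, $F_t$ and $U_t$ are $(\ell+t)$-local, and row $i$ of $F_t$ is supported within distance $t$ of $i$. Consequently $\Phi x$ is $(\ell+2T)$-local for any stored $x$.

In Step 3, all the $\widehat F_t$ and all the sets $U_t$ are therefore $(\ell+2T)$-local. This radius does not grow with $t$, because these objects are read off from stored coefficients.

So the next iterate is $(\ell+2T+1)$-local. The number of iterations is constant, so all radii are $O(T)=O(\log b)$.

*Sweeps.* We can visit all entries of an $\ell$-local vector by fetching balls of radius $\ell$, as in [21], around $\lceil s/\Delta^{\ell+1}\rceil$ nodes at a time. We call this a sweep. It takes $O(\ell b\Delta^{\ell+1})=b^{O(1)}$ passes and $O((s+\Delta^{\ell+1})\log n)$ bits for the balls.

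Within one ball we replay the history of the algorithm in exact rational arithmetic. Each iteration evaluates polynomials of degree $O(T)$, selected by comparisons, so it multiplies the bit length of a common denominator by $O(T)$. All numbers therefore have $(\log n)^{O(1)}$ bits, and the workspace is $(b\log n)^{O(1)}$.

One sweep computes $g(z)$ or $\sum_t\|\widehat F_t\|^2$. One sweep also computes $\Phi^\top v=\Omega^\top A(U)^Tv$ for any $O(T)$-local vector $v$, by accumulating $s$ sums.

*Applying $\Gamma$.* Start from $x=0$ and repeat
$$
x\leftarrow x+\Phi^\top(v-\Phi x)/L\tag{7}
$$
$J$ times. Each repetition multiplies $v-\Phi x$ by $I-\Phi\Phi^\top/L$, so the result satisfies $\Phi x=\Gamma v$.

A column of $F_t\Xi_t$ is obtained from a column of $\Xi_t$ by $2t-1$ applications of $\Gamma$ and $t-1$ applications of matrices $A(U_{t'})$. After each application of $\Gamma$, the vector is again represented by $s$ coefficients. Step 3 thus takes $O(uT'^2J)=(b\log n)^{O(1)}$ sweeps.

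*Precision.* Round $x$ after each use of (7). The linear part $I-\Phi^\top\Phi/L$ is a contraction, so the errors add over the $J$ repetitions. They are then multiplied by $\Phi$ and by $O(\log n)$ matrices of norm at most two. All magnitudes and amplification factors are $n^{O(1)}$. Hence $O(\log n)$ bits per entry meet the tolerance in Step 3. The sets $U_t$ are defined exactly from the rounded surrogates, which is what Section 3 assumes. ∎

### 4.2 Reducing a constraint stream to $(\mathcal P)$

We first reduce the number of constraints. The same sample must be reproduced in every pass, so its seed has to be short.

**Lemma 4.2.** For an integer $1\le\kappa\le n^{O(1)}$, a seed of $O((n/\kappa+\log n)\log n)$ bits selects a subinstance with the following properties, with probability at least $9/10$. It has $O(n\kappa^{2r})$ constraints, and its value of $\mathrm{opt}$ is within $2\epsilon$ of the original one.

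*Proof.* Divide the variables into $\kappa$ groups of size at most $\lceil n/\kappa\rceil$. The *type* of a constraint is the tuple of groups containing its variables. For each type and each assignment to its groups, consider the set of satisfied constraints of that type. Together with the set of all constraints, these are at most $2\kappa^rq^{r\lceil n/\kappa\rceil}$ sets. Let $t\ge4$ be the least even integer for which $2^t$ is at least $80$ times this number. Then $t=O(n/\kappa+\log n)$.

Put $m_1:=8t\kappa^{2r}/\epsilon^2$. If $m\le m_1$, keep every constraint. Otherwise sample the constraints $t$-wise independently at a rate $\varphi$, a power of $1/2$ with $m_1\le\varphi m<2m_1$. A random polynomial over a binary field does this with $O(t\log n)$ seed bits.

Bellare and Rompel [5] proved that a sum $S$ of $t$-wise independent variables in $[0,1]$, with $t\ge4$ even, satisfies
$$
\Pr\big[|S-\mathbb ES|\ge x\big]\le8\Big(\frac{t\,\mathbb ES+t^2}{x^2}\Big)^{t/2}.
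$$
Let $S$ count the sampled members of one of our sets, and take $x=\epsilon\varphi m/\kappa^r$. The bound is then at most $8\cdot2^{-t}$. So with probability at least $9/10$, no set deviates by $x$.

Summing over types, the sampled count of satisfied constraints, divided by $\varphi$, is within $\epsilon m$ of the true count for every assignment. The same holds for the total number of constraints. Both claims follow. ∎

For $\Lambda\ge1$, define the penalized value
$$
s_\Lambda:=\max\ \frac1m\sum_e\big[\mathbb E_{\pi_e}P_e-\Lambda\|\mathrm{Gram}_e(u)-\mathbb E_{\pi_e}E_a\|_1\big],
$$
where all vectors range over the unit ball.

We use the robustness theorem of Raghavendra and Steurer [25]. It states that if vectors and distributions satisfy every equation of $(\mathcal S)$ up to an additive error $x$ and have objective value $v$, then $\mathrm{sdp}\ge v-O_{q,r}(\sqrt x)$. Their formulation requires $\|u_0\|=1$ exactly; normalizing $u_0$ changes the errors by $O(x)$.

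**Lemma 4.3.** There is an integer $\Lambda=\Lambda(q,r,\epsilon)$ such that every instance satisfies
$$
\alpha(\mathcal F)\,s_\Lambda-\epsilon\le\mathrm{opt}\le s_\Lambda .
$$

*Proof.* An assignment incurs no penalty, which gives the right inequality. In particular $s_\Lambda\ge0$, so at a maximizer the average $\ell_1$ violation is at most $1/\Lambda$. Discard the constraints whose violation exceeds $\Lambda^{-1/2}$. There are at most $m\Lambda^{-1/2}$ of them.

Apply the robustness theorem and the definition of $\alpha(\mathcal F)$ to the remaining instance. It has an assignment satisfying at least
$$
\alpha(\mathcal F)\,m\big(s_\Lambda-\Lambda^{-1/2}-O_{q,r}(\Lambda^{-1/4})\big)
$$
constraints. Take $\Lambda$ large. ∎

To bound the degrees we use the expander replacement of [20]. We need the Margulis–Gabber–Galil graphs [14, Section 8]. For every positive integer $d$, there is an explicit 8-regular multigraph on $\mathbb Z_d^2$ whose nontrivial adjacency eigenvalues are at most $5\sqrt2$. Its nontrivial Laplacian eigenvalues therefore exceed $1/2$.

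**Lemma 4.4.** An instance with $m$ constraints defines a problem $(\mathcal P)$ with $N=2hm$ and $\Delta=h+7$ such that, for a constant $\sigma=\sigma(q,r,\epsilon)>0$,
$$
s_\Lambda\le2hf^*/\sigma\le s_\Lambda+\epsilon .
$$
The records of any $B$ nodes can be fetched with three passes and $O(B\log n)$ bits.

*Proof.* For each constraint $e$ and each of its $h$ vector indices, create one *port* and one *spare* node. The ports of $e$ form the block $S_e$.

If a vector index occurs in $d$ constraints, list its $d$ ports in stream order, followed by its $d$ spares. Place the expander on the first $\lceil\sqrt d\,\rceil^2\le2d$ nodes of this list, and call these nodes a *cloud*. Let $\mathcal L$ be the Laplacian of the union of the clouds. Put
$$
\Lambda':=\lceil2h^3\Lambda^2/\epsilon\rceil,\quad \sigma:=\frac1{2(16\Lambda'+h\Lambda)},\quad C:=-\sigma\Lambda'\mathcal L,\quad \rho:=\sigma\Lambda,\quad p_e:=\sigma P_e .
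$$
The three assumptions on $(\mathcal P)$ hold.

Giving all nodes of a cloud the same vector proves the left inequality. For the right one, take Gram vectors of a feasible $X$, and assign to each vector index the mean of its cloud. Let $t_i$ be the distance from the vector of port $i$ to that mean.

The spectral gap gives $\mathcal L\bullet X\ge\frac12\sum_it_i^2$. Replacing the port vectors by the means changes $X[S_e]$ by at most $2h\sum_{i\in S_e}t_i$ in $\|\cdot\|_1$. There are $hm$ ports, so
$$
\frac{Nf^*}\sigma\le ms_\Lambda+hm\max_{t\ge0}\Big(2h\Lambda t-\frac{\Lambda'}2t^2\Big)\le m(s_\Lambda+\epsilon).
$$

A node is named by the stream position of its constraint, its place in the block, and one bit for port or spare. For all requested nodes simultaneously, the first pass reads their constraints. The second finds $d$ and each node's rank in its list, which determine the ranks of its expander neighbors. The third converts those ranks to names. ∎

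### 4.3 The main theorem

**Theorem 4.5.** For every $\mathcal F$ and $\epsilon>0$ there is a constant $c$ with the following property. For all $2\le k\le n$, a randomized polynomial-time streaming algorithm uses at most $(k\log n)^c$ passes and $O(n/k)+(k\log n)^c$ bits, and with probability at least $2/3$ outputs a number $v$ with
$$
(\alpha(\mathcal F)-\epsilon)\,\mathrm{opt}\le v\le\mathrm{opt}.
$$
In particular, it attains the ratio $\alpha_{GW}-\epsilon$ for Max-Cut on arbitrary graphs.

*Proof.* Count the constraints in one pass and apply Lemma 4.2 with $\kappa=\lceil k\log n\rceil$. The seed occupies $O(n/k+\log^2n)$ bits. Abort if the sample exceeds the size bound. In later passes, ignore the unselected constraints.

Lemma 4.4 turns the sample into a problem $(\mathcal P)$ with $N\le n(k\log n)^{O(1)}$. Choose
$$
b:=\min\big\{N,\ 1+\lceil kN\log^4n/n\rceil\big\}\le(k\log n)^{O(1)},
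$$
and choose $\beta$ with $18h\beta/\sigma\le\epsilon$. Lemma 4.1 gives the stated bounds on passes, memory and time.

With probability at least $4/5$, the conclusions of both Lemma 4.2 and Theorem 3.8 hold. By Lemma 4.4, the output of Algorithm 2.2 multiplied by $2h/\sigma$ is then a number $\widehat s$ within $2\epsilon$ of the value $s_\Lambda$ of the sample. Lemmas 4.2 and 4.3 give
$$
\alpha(\mathcal F)\,\widehat s-5\epsilon\le\mathrm{opt}\le\widehat s+4\epsilon .
$$
Output a rational $v$ between $\alpha(\mathcal F)\widehat s-6\epsilon$ and $\alpha(\mathcal F)\widehat s-5\epsilon$. Then $\alpha(\mathcal F)\,\mathrm{opt}-10\epsilon\le v\le\mathrm{opt}$. A random assignment shows that $\mathrm{opt}\ge q^{-r}$, so rescaling $\epsilon$ finishes the proof. ∎

Taking $k$ to be a power of $\log n$, or a sufficiently small power of $n$, gives the two regimes stated in Section 1.

## 5 Conclusion

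The approximation ratio of the basic semidefinite relaxation can be attained on a stream in sublinear space with polylogarithmically many passes. Consequently, the one-pass linear space lower bound for Max-Cut does not extend to polylogarithmically many passes at any constant ratio below $\alpha_{GW}$. For $n^\gamma$ passes with fixed $0<\gamma<1/3$, Theorem 4.5 and [8] place the space needed for any ratio in $(1/2,\alpha_{GW})$ between $n^{\Omega(1)}$ and $n^{1-\Omega(1)}$.

Our exponent $c$ is exponential in a power of $1/\epsilon$, and we make no claim of practical efficiency. The proof does not give polylogarithmically many passes and $n^{1-\Omega(1)}$ bits simultaneously. Deciding whether that is possible is a natural next problem.
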